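\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\HH}{{\mathbb H}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\li}{li}

\title{Counting closed billiard trajectories in hyperbolic polygons and polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
If a hyperbolic polyhedron tiles space by reflections, the lengths of
its closed billiard trajectories obey the prime geodesic theorem. In
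this paper, we prove that the same law holds for every compact
polyhedron in $\HH^n$, $n\ge2$, convex or not and whatever its angles:
the number of closed trajectories of length at most $L$ is
$\li(e^{(n-1)L})$, with a power saving error term. The proof uses a
subexponential bound for the complexity of the singularities and an
uncertainty principle on the space of geodesics.
\end{abstract}

\tableofcontents

\section{Introduction}

A billiard ball in a polygon or polyhedron ${\bf P}$ in hyperbolic
space $\HH^n$ rolls along a geodesic at unit speed until it meets a
wall, where it is reflected like a ray of light. Its path is a
{\em billiard trajectory}. Paths which run into a corner or an edge
are discarded. A trajectory which repeats itself is {\em closed}, and
we would like to know how long the closed trajectories are.

Since the work of Artin \cite{Art}, precise answers have come from
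tables which tile hyperbolic space by reflections. Closed trajectories
are then closed geodesics of an orbifold, and the theory of discrete
groups applies. In this way Parker, Peyerimhoff and Siburg \cite{PPS}
proved a conjecture from \cite{CPS}: among ideal polygons, the regular
one minimises the average length of any family of cyclically related
closed trajectories. Parker and Somvanshi \cite{PS} obtained a similar
result for right-angled polygons. For such tables the distribution of
all the lengths is given by the prime geodesic theorem, which goes
back to Huber \cite{Hub} and Selberg.

A typical table does not tile. The group generated by its reflections
is not discrete, there is no Selberg trace formula, and the billiard
flow is torn apart along the trajectories which hit the edges. For
polygons, the theory of hyperbolic maps with singularities gives
exponential lower bounds for the number of closed trajectories
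\cite{KS,LM}. The number of billiard sequences grows exponentially
\cite{GT}, at a rate recently computed for some regular polygons
\cite{SW}. In higher dimensions, Badt and Ostrover \cite{BO} constructed
a closed trajectory in the regular simplex. We know of no asymptotic
formula for a table which is unrelated to a discrete group.

By a {\em compact polyhedron} we mean a finite union ${\bf P}$ of
compact convex $n$-dimensional polyhedra such that the interior of
${\bf P}$ is connected. A trajectory may hit $\partial{\bf P}$ only
transversally, at points near which ${\bf P}$ is a half-space. Closed
trajectories $\gamma$ are oriented, traversed once, and have no
preferred starting point. Let $\ell(\gamma)$ be the length of $\gamma$,
and let $N_{\bf P}(L)$ be the number of $\gamma$ with
$\ell(\gamma)\le L$. Let $\nu$ be the Liouville probability measure on
the space $S{\bf P}$ of unit vectors based in ${\bf P}$, and put
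$\li(x)=\int_2^x dr/\log r$. Our main result is the following.

\begin{thm}\label{thm:main}
For every compact polyhedron ${\bf P}\subset\HH^n$, $n\ge2$, there is
$c>0$ such that
$$N_{\bf P}(L)=\li\big(e^{(n-1)L}\big)+O\big(e^{(n-1-c)L}\big).$$
Moreover, the closed trajectories are equidistributed: for continuous
$f$ on $S{\bf P}$,
$$\lim_{L\to\infty}\frac{\sum_{\ell(\gamma)\le L}\int_\gamma f}
{\sum_{\ell(\gamma)\le L}\ell(\gamma)}=\int f\,d\nu .$$
\end{thm}

The leading term does not see the table. Its shape appears when we
compare lengths with numbers of reflections. This gives an average
length function which, unlike that of \cite{PPS}, involves all closed
trajectories at once.

\begin{cor}\label{cor:mean}
Let $q(\gamma)$ be the number of reflections of $\gamma$. Then
$$\lim_{L\to\infty}\frac{\sum_{\ell(\gamma)\le L}\ell(\gamma)}
{\sum_{\ell(\gamma)\le L}q(\gamma)}
=\frac{|\Sp^{n-1}|\,{\rm vol}({\bf P})}{|{\mathbb B}^{n-1}|\,{\rm area}(\partial{\bf P})},$$
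where $\Sp^{n-1}$ and ${\mathbb B}^{n-1}$ are the Euclidean unit sphere
and ball. Among convex hyperbolic $k$-gons of given perimeter, this
average length per reflection is uniquely maximised by the regular
polygon.
\end{cor}

The estimate behind Theorem \ref{thm:main} also controls the billiard
flow $\varphi_t$.

\begin{thm}\label{thm:mix}
For every compact polyhedron ${\bf P}\subset\HH^n$ and $0<a<1$ there
are $c,C>0$ such that, for $a$-H\"older functions $f,h$ on $S{\bf P}$
and $t\ge0$,
$$\Big|\int f\cdot h\circ\varphi_t\,d\nu-\int f\,d\nu\int h\,d\nu\Big|
\le Ce^{-ct}\|f\|_{C^a}\|h\|_{C^a}.$$
\end{thm}

Both theorems hold, with the same proofs, for the geodesic flow on a
compact connected hyperbolic cone-manifold with arbitrary cone angles.
There one counts the closed geodesics which avoid the singular locus.
We do not treat ideal vertices, and the exponent $c$ is not explicit.

For smooth negatively curved manifolds, the asymptotic formula is due
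to Margulis \cite{Mar}, and power savings are proved in
\cite{PoS,GLP} for surfaces and under pinching conditions. For $n=2$,
Theorem \ref{thm:mix} is close to the result of Baladi and Liverani
\cite{BL} on three-dimensional contact flows with singularities, which
assumes ergodicity, transversality and subexponential complexity. A
complexity assumption also underlies the work of B\'alint and T\'oth
\cite{BT} on dispersing billiard maps in higher dimensions. Here
ergodicity and the complexity bound are proved for every table.

Here is the plan of the proof. We record each segment of a trajectory
by the two ideal endpoints of its line. The billiard map then acts by
M\"obius transformations, expanding one endpoint and contracting the
other. The first task is to show that only subexponentially many
billiard sequences accumulate at any one line. In Pl\"ucker coordinates
the billiard map is piecewise linear, and we argue by induction over
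flags. This follows the spirit of Buzzi's proof that piecewise
isometries have zero entropy \cite{Buz} (see also \cite{KR,Bed}),
although our map is not conformal. Next we prove ergodicity by a
version of the argument of Hopf, Sinai and Chernov \cite{SC}, phrased
in terms of functions of bounded variation.

We then study transfer operators twisted by the length. As in Baladi
and Gou\"ezel \cite{BG}, we use interpolation and the fact, due to
Strichartz \cite{Str}, that sharp cut-offs act on Sobolev spaces of
small order. At high frequency a function cannot vary slowly in both
endpoints. This is our form of the cancellation exploited by Dolgopyat
\cite{Dol}, Liverani \cite{Liv} and Tsujii \cite{Tsu}, and it shows
that one fixed power of the operator is a contraction. Finally, we
count almost closed trajectories and close them up, following Margulis.
The complexity bound enters a second time here, to show that few of
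them pass near an edge.

Section \ref{sec:lines} sets up the notation, and Sections
\ref{sec:compl} to \ref{sec:count} carry out these steps in order.
Appendix \ref{app:cross} bounds the number of reflections in unit time.

\section{Billiard sequences and the space of lines}\label{sec:lines}

Put $d=n-1$. Positive constants $c,C$ may change from line to line, and
depend only on the table unless indicated. We write $a\asymp b$ for
$ca\le b\le Ca$. It is convenient to work with convex pieces. Their
closed faces of codimension one and two are called {\em facets} and
{\em ridges}.

\begin{dfn}\label{dfn:table}
A \emph{table} consists of finitely many compact convex $n$-dimensional
polyhedra in $\HH^n$, its \emph{cells}, an involution $F\mapsto F^*$ of
the set of their facets, and isometries $r_F$ with $r_F(F)=F^*$ and
$r_{F^*}=r_F^{-1}$. We require that $r_F$ maps the cell of $F$ to the
side of $F^*$ opposite to the cell of $F^*$, and that any two cells are
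joined by a chain of paired facets. A trajectory which reaches $F$ is
carried by $r_F$ into the cell of $F^*$. It is \emph{regular} if it
meets no ridge.
\end{dfn}

Cone-manifolds are glued in this way. To turn ${\bf P}$ into a table,
cut it along the hyperplanes bounding its convex constituents. For
$F\subset\partial{\bf P}$, let $F^*=F$ and let $r_F$ be the reflection
in $F$. Otherwise let $F^*$ be the same facet of the neighbouring cell
and $r_F={\rm id}$. Regular trajectories are billiard trajectories. The
billiard trajectories through ridges created by the cutting are dealt
with at the end of Section \ref{sec:count}.

Let $\Sp=\Sp^d$ be the boundary of the ball model, with the chordal
metric, and let $o$ be the origin. The conformal factor of an isometry
$g$ satisfies
\begin{equation}\label{eq:mob}
|g\xi-g\xi'|^2=|g'(\xi)|\,|g'(\xi')|\,|\xi-\xi'|^2\qquad(\xi,\xi'\in\Sp).
\end{equation}
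We write $x=(u,s)$ for the oriented line from $s$ to $u$. In the
hyperboloid model it is
$x(\theta)=(e^\theta\hat u+e^{-\theta}\hat s)/|u-s|$, where
$\hat u=(1,u)$, and $x(0)$ is its nearest point to $o$. Since
$g\hat u=|g'(u)|^{-1}\widehat{gu}$, we have
\begin{equation}\label{eq:beta}
g(x(\theta))=(gx)(\theta-\beta_g(x)),\qquad
\beta_g(u,s)=\tfrac12\log\frac{|g'(u)|}{|g'(s)|}.
\end{equation}

Let $Y$ be a disjoint union of copies of $\Sp\times\Sp$, one for each
cell, with the maximum metric on each copy and different copies far
apart. Let $\Lambda\subset Y$ consist of the lines meeting the interior
of their cell, and $Z\subset Y$ of those meeting a ridge of their cell.
Let $\Lambda_F\subset\Lambda$ consist of the lines which leave their
cell through the relative interior of $F$. The sets $\Lambda_F$ are
open and disjoint, and they cover $\Lambda\setminus Z$. The boundaries
of $\Lambda$ and $\Lambda_F$ lie in $Z$. On $\overline\Lambda$ we have
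$|u-s|\ge c_0>0$. The set $Z$ is compact and semialgebraic of dimension
at most $2d-1$, so its $\eps$-neighbourhood has measure $O(\eps)$.

\begin{dfn}
The \emph{billiard map} is given on $\Lambda_F$ by $Tx=r_Fx$, regarded
as a line of the cell of $F^*$. For a \emph{word} $w=(F_1,\dots,F_m)$
of length $|w|=m$ put $g_w=r_{F_m}\cdots r_{F_1}$ and
$$\Lambda_w=\{x: T^{k-1}x\in\Lambda_{F_k}\text{ for }1\le k\le m\}.$$
We only consider words with $\Lambda_w\ne\emptyset$, that is, billiard
sequences. On $\Lambda_w$ put $\beta_m=\beta_{g_w}$, and let
$\beta=\beta_1$.
\end{dfn}

By \eqref{eq:mob}, $T$ preserves $d\mu=|u-s|^{-2d}du\,ds$. The
{\em time reversal} $\iota(u,s)=(s,u)$ satisfies
$\iota T\iota=T^{-1}$ and $\beta\circ\iota T=\beta$. We have
$\beta_m=\sum_{k<m}\beta\circ T^k$. By \eqref{eq:beta}, $\beta$ differs
from the length of the chord cut out by the cell by a bounded
coboundary. Hence closed regular trajectories are the periodic orbits
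of $T$, and their lengths are the sums of $\beta$ over these orbits.
Also, the Liouville measure $d\mu\,d\theta$ of the table has total mass
$M=\int_\Lambda\beta\,d\mu$. By Lemma \ref{lm:cross},
\begin{equation}\label{eq:linear}
cm-C\le\beta_m\le Cm.
\end{equation}

\begin{lm}\label{lm:box}
Let $x=(u,s)\in\Lambda_w$, $g=g_w$ and $t=\beta_g(x)$. For
$\eps\le c$ consider the box
$Q_w(x,\eps)=g^{-1}B(gu,\eps)\times B(s,\eps)$.
\begin{itemize}
\item[(a)] We have $|g'|\asymp e^{t}$ on the first factor and
$|g'|\asymp e^{-t}$ on the second, and on each of them $|g'|$ varies by
a factor $1+O(\eps)$. In particular, the first factor contains
$B(u,c\eps e^{-t})$.
\item[(b)] For every prefix $v$ of $w$, the set $g_vQ_w(x,\eps)$ has
diameter $O(\eps)$.
\end{itemize}
\end{lm}

\begin{proof}
As $x,gx\in\Lambda$, \eqref{eq:mob} gives $|g'(u)||g'(s)|\asymp1$, so
$|g'(u)|\asymp e^t$. For $|\xi-s|\le c_0/2$ we get
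$$|g'(\xi)|=\frac{|g\xi-gu|^2}{|g'(u)|\,|\xi-u|^2}\le Ce^{-t}.$$
Thus $|g\xi-gs|\le C|\xi-s|$, and the same formula now yields
$|g'(\xi)|=|g'(s)|(1+O(|\xi-s|))$ near $s$. Treating $g^{-1}$ near $gu$
likewise proves (a). For (b), write $w=vv'$. The factors of the image
are $g_{v'}^{-1}B(gu,\eps)$ and $g_vB(s,\eps)$. Apply (a) to $v'$ and
$v$, and use \eqref{eq:linear}.
\end{proof}

\begin{lm}\label{lm:convex}
Every \emph{slice} $\{u:(u,s)\in\Lambda_w\}$ becomes convex under
stereographic projection from $s$.
\end{lm}

\begin{proof}
Use the upper half-space with $s=\infty$. Geodesic segments project
vertically to straight segments, so convex sets have convex
projections. The direction in which a vertical line crosses a given
hyperplane does not depend on the line. So the slice is empty or is the
intersection of the projections of the open facets
$(r_{F_{k-1}}\cdots r_{F_1})^{-1}F_k$.
\end{proof}

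\section{The complexity of the singularities is subexponential}\label{sec:compl}

Let $K_m$ be the largest number of words $w$ of length $m$ for which
the sets $\overline{\Lambda_w}$ have a common point. By compactness,
there is $\delta_m>0$ such that a set of diameter at most $\delta_m$
meets at most $K_m$ of them. The main result of this section is the
following.

\begin{prop}\label{prop:compl}
We have $\frac1m\log K_m\to0$ as $m\to\infty$.
\end{prop}

We first linearise the problem. Let $V=\bigwedge^2\RR^{n+1}$ and
$\hat x=\hat s\wedge\hat u\in V$. In the hyperboloid model, a cell is
given by linear inequalities $e_F\ge0$. If $p$ is a point of $x$ inside
the cell, the forward ray is represented by $p+\lambda\hat u$,
$\lambda\ge0$. So $x\in\Lambda_F$ if and only if
$e_F(\hat u)/e_F(p)<e_{F'}(\hat u)/e_{F'}(p)$ for all other facets $F'$
of the cell. This says that $(e_F\wedge e_{F'})(\hat x)>0$.

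The {\em constraints} of $w=(F_1,\dots,F_m)$ are the linear forms
$$(e_{F_k}\wedge e_{F'})\circ r_{F_{k-1}}\cdots r_{F_1}$$
on $V$, where $1\le k\le m$ and $F'\ne F_k$ belongs to the cell of
$F_k$. They are positive at $\hat x$ for $x\in\Lambda_w$, and so on a
non-empty open cone. Two different words of equal length which start in
the same cell have a pair of opposite constraints.

\begin{dfn}
A \emph{$k$-flag over $x\in\overline\Lambda$} is a sequence
${\bf y}=(y_0,\dots,y_k)$ of linearly independent vectors in $V$, where
$y_0$ is a positive multiple of $\hat x$. A word $w$ is
\emph{compatible} with ${\bf y}$ if $x\in\overline{\Lambda_w}$ and, for
each constraint $\omega$ of $w$, the sequence
$\omega(y_0),\dots,\omega(y_k)$ is zero or has a positive first
non-zero term. Let $K^{(k)}_m$ be the largest number of words of length
$m$ compatible with one $k$-flag.
\end{dfn}

Each $p\in\HH^n$ defines a Euclidean norm
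$|y|_p^2=\langle y,y\rangle+2\langle y,p\rangle^2$ on Minkowski space,
hence on $V$ and on its quotients and exterior powers. These norms
satisfy $|gy|_{gp}=|y|_p$. We need two lemmas.

\begin{lm}\label{lm:arr}
For every finite set $\Omega$ of non-zero linear forms on $V$ there is
$\delta>0$ with the following property. For any subspace $E\subset V$
and any $y\in V/E$ with $|y|_o=1$ there is $y^*\in V/E$, $y^*\ne0$,
such that: if $\omega\in\Omega$ vanishes on $E$ and $\omega(y')\ge0$
for some $y'$ with $|y'-y|_o\le\delta$, then $\omega(y^*)\ge0$.
\end{lm}

\begin{proof}
Normalise the forms to have norm one, and identify $V/E$ with
$E^\perp$. Since $\Omega$ is finite, there is $A\ge1$ such that
$\dist(y,\bigcap_{\Omega'}\ker\omega)\le A\max_{\Omega'}|\omega(y)|$
for all $y\in V$ and all non-empty $\Omega'\subset\Omega$. Put
$a_j=(2A)^{-j}$. For some $1\le j\le|\Omega|+1$, no $|\omega(y)|$ lies
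in $(a_{j+1},a_j]$. Let $y^*$ be the nearest point to $y$ in the common
kernel of the forms with $|\omega(y)|\le a_{j+1}$. Then
$|y^*-y|_o\le a_j/2<1$, so $y^*\notin E$. Each form either vanishes at
$y^*$ or has constant sign on the ball of radius $a_j$ about $y$. Take
$\delta=a_{|\Omega|+1}$.
\end{proof}

\begin{lm}\label{lm:classes}
Let $x$ be a line, $E\subset V$ a subspace, $\delta>0$ and $L\ge1$.
After positive rescaling, the non-zero vectors of $V/E$ fall into at
most $C_\delta L^C$ classes, such that any $y,y'$ in the same class
satisfy $|y-y'|_{x(\theta)}\le\delta|y|_{x(\theta)}$ for all
$|\theta|\le L$.
\end{lm}

\begin{proof}
Wedging with a basis of $E$ embeds $V/E$ in an exterior power of $V$,
and this embedding is a similarity for every norm $|\cdot|_p$. In a
basis of $\RR^{n+1}$ made of $\hat u,\hat s$ and an orthonormal basis
of their complement, all the norms $|\cdot|_{x(\theta)}$ are diagonal,
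with weights proportional to $e^{-\theta}$, $e^{\theta}$ and $1$. So
the exterior power has coordinates in which
$|y|^2_{x(\theta)}=\sum_ie^{2a_i\theta}y_i^2$, where $|a_i|\le A$ and
$A$ depends only on $n$. Rescale so that $\sum y_i^2=1$. Then
$|y|_{x(\theta)}\ge e^{-AL}$. Let $\delta'$ be a small multiple of
$\delta$. For each $i$, record either that
$|y_i|\le\delta'e^{-2AL}$, or the sign of $y_i$ and the integer part of
$\log|y_i|/\delta'$. Vectors with the same record form a class.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compl}]
If $vw$ is compatible with ${\bf y}$, then $v$ is compatible with
${\bf y}$ and $w$ with $g_v{\bf y}$. So $K_m^{(k)}$ is
submultiplicative in $m$, and $\tau_k=\lim\frac1m\log K_m^{(k)}$ exists.
We have $K_m^{(0)}=K_m$. A basis of $V$ is compatible with at most one
word of each length, so $\tau_{\dim V-1}=0$. It suffices to prove that
$\tau_k\le\tau_{k+1}$.

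Fix $m$, and let $\delta$ be given by Lemma \ref{lm:arr} for the
constraints of all words of length $m$. Let ${\bf y}$ be a $k$-flag
over $x$, with span $E$. For each word $w$ of length $jm$ compatible
with ${\bf y}$, choose $y_w\notin E$ at which all constraints of $w$
are positive. Then $w$ is compatible with $({\bf y},y_w)$. Sort the
words according to the class of $y_w$ in Lemma \ref{lm:classes}, with
$L=Cjm$ and a small multiple of $\delta$ in place of $\delta$.

Consider the words $w$ in one class which share a prefix $v$, where $m$
divides $|v|<jm$. By \eqref{eq:beta}, $g_v$ maps a point $x(\theta)$
with $|\theta|\le L$ to within a bounded distance of $o$. So, after a
common rescaling, the vectors $g_vy_w\in V/g_vE$ are within $\delta$ of
one unit vector for $|\cdot|_o$. The next $m$ letters of $w$ are
compatible with $(g_v{\bf y},g_vy_w)$. By Lemma \ref{lm:arr}, they are
therefore compatible with a single flag $(g_v{\bf y},y^*)$, independent
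of $w$. Hence there are at most $K_m^{(k+1)}$ possibilities for these
letters, and
$$K^{(k)}_{jm}\le C_m\,j^C\big(K_m^{(k+1)}\big)^j .$$
Let $j\to\infty$ and then $m\to\infty$.
\end{proof}

Consequently, an endpoint nearly determines a billiard sequence. We
write $e^{o(t)}$ for a quantity which is at most $C_\eta e^{\eta t}$
for every $\eta>0$.

\begin{cor}\label{cor:words}
Let $t\ge0$ and let $B\subset\Sp$ be a ball of radius $e^{-t}$. There
are at most $e^{o(t)}$ words $w$ for which some $(u,s)\in\Lambda_w$
satisfies $\beta_{|w|}(u,s)\le t$ and $u\in B$. The same holds with
$g_ws\in B$ in place of $u\in B$.
\end{cor}

\begin{proof}
Fix $m$ with $K_m\le e^{\eta m}$, and let $\rho$ be a small multiple of
$\delta_m$. Cover $B\times\Sp$, in each copy, by $O_\eta(1)$ products
of balls of radii $\rho e^{-t}$ and $\rho$. Suppose that $x,x'$ lie in
one such product and belong to words, as in the statement, with a
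common prefix $v$. By \eqref{eq:linear}, $\beta_{|v|}(x)\le t+C$. So
$x'\in Q_v(x,C\rho)$, and $\dist(g_vx,g_vx')\le\delta_m/2$ by Lemma
\ref{lm:box}. This leaves at most $K_m$ choices for the next $m$
letters. As $|w|\le C(t+1)$, there are at most
$C_\eta(t+1)e^{C\eta t}$ words. The second statement follows by time
reversal.
\end{proof}

\section{The billiard map is ergodic}\label{sec:erg}

We use three facts about functions of bounded variation on an open set
in $\RR^{2d}$; see \cite[Theorem 3.103, Lemma 3.76, Theorem 3.77]{AFP}.
A partial derivative of $f$ is a finite measure if the variation of $f$
along the corresponding lines is integrable, and it is then the
integral of the derivatives along these lines. If $f\in BV$, then $Df$
vanishes on sets of zero $(2d-1)$-dimensional Hausdorff measure.
Finally, the restriction of $Df$ to a $C^1$ hypersurface is a scalar
measure times the unit normal.

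\begin{prop}\label{prop:erg}
The map $T$ is ergodic with respect to $\mu$.
\end{prop}

\begin{proof}
Let $f$ be a real Lipschitz function on $Y$. The upper limits $f^+$ and
$f^-$ of its forward and backward Birkhoff averages agree almost
everywhere. We must show that they are constant. Let $Z_k^+$ be the set
of $x\in\Lambda$ at which $T^k$ is defined but $T^{k+1}$ is not. Put
$Z^+=\bigcup_kZ_k^+$ and $Z^-=\iota Z^+$.

Work in a product of coordinate cubes with closure in $\Lambda$, and
let $I$ run over the segments parallel to one of the $s$-coordinate
axes. The points of an interval in $I\setminus Z^+$ have the same
infinite billiard sequence. By \eqref{eq:mob} and Lemma \ref{lm:box},
$T^k$ contracts this interval by $Ce^{-ck}$, so $f^+$ is constant on it.
The set $Z_k^+$ is semialgebraic of positive codimension, so almost
every $I$ meets it in a finite set. For small $\eps$, the
$\eps$-interval about a point of this set lies in
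$$\{x:\dist(T^kx,Z)\le C\eps e^{-ck}\}.$$
Since $\mu$ is invariant, this set has measure at most $C\eps e^{-ck}$.
Fatou's lemma gives $\int\#(I\cap Z_k^+)\,dI\le Ce^{-ck}$. Thus $f^+$
is a step function on almost every $I$, with an integrable number of
jumps. So $D_sf^+$ is a locally finite measure on $\Lambda$
concentrated on $Z^+$. Likewise, $D_uf^+=D_uf^-$ is a locally finite
measure concentrated on $Z^-$.

Consider the countably many subspaces $H\subset\HH^n$ spanned by the
images of ridges under the group generated by the $r_F$. A line in
$Z^+$ meets some $H$ in exactly one point, at or after its exit from
its cell. A line in $Z^-$ does so at or before its entry. So a line in
$Z^+\cap Z^-$ joins two distinct points of subspaces $H,H'$. Therefore
$Z^+\cap Z^-$ is covered by countably many smooth images of manifolds
of dimension $2(n-2)=2d-2$, and $Df^+$ vanishes on it.

Write $H=\{e_1=e_2=0\}$. The lines which meet $H$ in exactly one point
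form an open subset $\Sigma$ of $\{(e_1\wedge e_2)(\hat s\wedge\hat u)=0\}$.
For such a line, fixing $s$ turns this equation into that of the
hyperplane spanned by $H$ and $s$, which cuts $\Sp$ transversally. So
$\Sigma$ is a smooth hypersurface whose normal has a non-zero
$u$-component. Now $D_uf^+$ vanishes on $\Sigma\cap Z^+$, because it is
concentrated on $Z^-$. Since $Df^+$ is normal to $\Sigma$, also
$D_sf^+$ vanishes there. Hence $D_sf^+=0$, and by symmetry $D_uf^+=0$.

The part of $\Lambda$ belonging to one cell is connected, so $f^+$ is
almost everywhere constant on it. By invariance, the constants agree
for cells with paired facets, and so for all cells.
\end{proof}

\section{Transfer operators and an uncertainty principle}\label{sec:transfer}

Fix a smooth symmetric real function $\Phi$ on $Y$ which equals
$\log|u-s|$ near $\overline\Lambda$, and extend $\mu$ to $Y$ by
$d\mu=e^{-2d\Phi}du\,ds$. Let $\|\cdot\|_2$ be the norm of $L^2(\mu)$
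and let $(f,h)=\int fh\,d\mu$. For $z\in{\mathbb C}$ define
$$(\cL_zf)(Tx)=e^{-z\beta(x)}f(x),$$
with $\cL_zf=0$ outside the image of $T$. For real $b$, the operator
$\cL_{ib}$ is a contraction of $L^2(\mu)$. For any operator $X$ put
$X^\sharp=\iota X^{\rm t}\iota$, where $X^{\rm t}$ is the transpose for
the pairing $(\cdot,\cdot)$. Time reversal gives $\cL_z^\sharp=\cL_z$.

Put $\alpha=1/4$. For a function $f$ on $\Sp$, let
$$[f]^2=\iint\frac{|f(u)-f(u')|^2}{|u-u'|^{d+2\alpha}}\,du\,du'.$$

\begin{dfn}
Let $b\in\RR$ and $0<\delta\le1$. For $f$ on $Y$ put
$\tilde f=e^{ib\Phi}f$ and $[f]_b^2=\int[\tilde f(\cdot,s)]^2ds$,
summed over the copies. Let $\cU$ be the Hilbert space with norm
$$\|f\|_\cU^2=\|f\|_2^2+\delta^{2\alpha}[f]_b^2 .$$
Let $\cS=\iota\,\cU$, and let $\cS'$ be its dual, so that
$\cU\subset L^2\subset\cS'$. Finally, let $\cH=[\cU,\cS']_{1/2}$ be the
complex interpolation space.
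\end{dfn}

The inclusions $\cU\subset\cH\subset\cS'$ are dense and have norm at
most one. By duality and the interpolation theorem
\cite[Theorem 4.1.2]{BeL},
\begin{equation}\label{eq:interp}
\|X\|_{\cS'}=\|X^\sharp\|_\cU,\qquad
\|X\|_\cH^2\le\|X\|_\cU\,\|X^\sharp\|_\cU .
\end{equation}
In this section, all constants are independent of $b$ and $\delta$.

\begin{prop}\label{prop:gap}
The operators $\cL_z$ on $\cH$ depend holomorphically on $z$. They
satisfy $\|\cL_{ib}\|_\cH\le C$ and
$\|\cL_z-\cL_{ib}\|_\cH\le C|z-ib|$ for $|z-ib|\le1$. Moreover, there
are $m$ and $b_0$ such that:
\begin{itemize}
\item[(a)] for every $b$ one can choose $\delta$ so that $\cL_{ib}^m$
is the sum of a compact operator on $\cH$ and one of norm at most $1/4$;
\item[(b)] for $|b|\ge b_0$ one can choose $\delta$ so that
$\|\cL_{ib}^m\|_\cH\le1/4$.
\end{itemize}
\end{prop}

The first ingredient is an inequality of Lasota--Yorke type.

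\begin{lm}\label{lm:LY}
Multiplication by the indicator function of $\Lambda_F$ has norm at
most $C$ on $\cU$. For all $m\ge1$,
$$[\cL_{ib}^mf]_b\le CK_m^{1/2}e^{-cm}[f]_b+C_m\|f\|_2 .$$
\end{lm}

\begin{proof}
We start with two inequalities on $\Sp$. Every slice $D$ satisfies
\begin{equation}\label{eq:hardy}
\int_D\frac{|f|^2\,du}{\dist(u,\partial D)^{2\alpha}}
\le C\big([f]^2+\|f\|_{L^2(\Sp)}^2\big),
\end{equation}
with $C$ independent of the word. Indeed, $D$ stays at distance $c_0$
from $s$. By Lemma \ref{lm:convex} we may therefore cut off $f$ and
assume that $D$ is a bounded convex open set in $\RR^d$. By convexity,
$\dist(u,\partial D)$ is at least $d^{-1/2}$ times the least distance
from $u$ to $\partial D$ in the $2d$ coordinate directions. Every
coordinate line meets $D$ in an interval. At both of its ends, apply
the one-dimensional Hardy inequality
$\int|f|^2|r|^{-2\alpha}dr\le C\int|\xi|^{2\alpha}|\hat f|^2d\xi$,
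valid for $0<\alpha<1/2$. Integrating over the lines gives
\eqref{eq:hardy}.

Secondly, let $f$ vanish outside disjoint open sets $D_j$. Separating
the pairs $u,u'$ which lie in a common $D_j$ from the others gives
\begin{equation}\label{eq:split}
[f]^2\le\sum_j\Big(\iint_{D_j\times D_j}
\frac{|f(u)-f(u')|^2}{|u-u'|^{d+2\alpha}}
+C\int_{D_j}\frac{|f|^2}{\dist(u,\partial D_j)^{2\alpha}}\Big).
\end{equation}
The first assertion follows from \eqref{eq:hardy} and \eqref{eq:split}.

Now put $h=\cL_{ib}^mf$. For $(u,s)\in\Lambda_w$ and $g=g_w$, the
formulas \eqref{eq:mob} and \eqref{eq:beta} give
$$\tilde h(gu,gs)=|g'(s)|^{ib}\,\tilde f(u,s).$$
The phase is constant on the slice $D_{w,s}$ of $\Lambda_w$. Apply
\eqref{eq:split} to $\tilde h$ and the slices of the disjoint sets
$g_w\Lambda_w$, integrate over the second variable, and pull back each
term by $g_w$. With $\lambda=|g'(s)|^{-1}\ge ce^{cm}$, the map $g$
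multiplies distances in $\overline{D_{w,s}}$ by a factor $\asymp\lambda$,
multiplies $du$ by a factor $\asymp\lambda^d$, and multiplies $ds$ by
$\lambda^{-d}$. So each term gains a factor $\asymp\lambda^{-2\alpha}$,
and
$$[h]_b^2\le Ce^{-cm}\Big([f]_b^2+\int\sum_w\int_{D_{w,s}}
\frac{|\tilde f|^2\,du}{\dist(u,\partial D_{w,s})^{2\alpha}}\,ds\Big).$$
Choose finitely many smooth real functions $\chi_j$ on $\Sp$ with
$\sum\chi_j^2=1$ and supports of diameter at most $\delta_m$. For fixed
$s$, each support meets at most $K_m$ slices. Apply \eqref{eq:hardy} to
$\chi_j\tilde f$ and use
$\sum_j[\chi_j\tilde f]^2\le2[\tilde f]^2+C_m\|\tilde f\|_{L^2(\Sp)}^2$.
The last integral is then at most $CK_m[f]_b^2+C_m\|f\|_2^2$.
\end{proof}

For small $\rho$, let $\kappa_\rho(\xi,\xi')\ge0$ be a smooth kernel on
$\Sp$ which depends only on $|\xi-\xi'|$, has integral one, vanishes
for $|\xi-\xi'|\ge\rho$, and has $C^j$ norm $O_j(\rho^{-d-j})$. Define
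$\sA$ by
$$\widetilde{\sA f}(u,s)=\int\kappa_\rho(u,u')\tilde f(u',s)\,du',$$
and put $\sB=\sA^\sharp$. Taking the transpose, we find
\begin{equation}\label{eq:B}
\widetilde{\sB f}(u,s)=\int\kappa_\rho(s,s')\,
e^{(2d+2ib)(\Phi(u,s)-\Phi(u,s'))}\tilde f(u,s')\,ds'.
\end{equation}
Part (c) below is the uncertainty principle.

\begin{lm}\label{lm:smooth}
The operators $\sA$ and $\sB$ have norm at most $C$ on $L^2$, and:
\begin{itemize}
\item[(a)] $[\sA f]_b\le[f]_b$ and $\|f-\sA f\|_2\le C\rho^\alpha[f]_b$;
\item[(b)] $[\sB f]_b\le C[f]_b+C((1+|b|)\rho)^\alpha\|f\|_2$;
\item[(c)] if $f$ vanishes outside $\Lambda$, $b\ne0$ and
$0<\rho_1\le c$, then
$$\|\sB f\|_2\le C(|b|\rho\rho_1)^{-d/2}\|f\|_2+C\rho_1^\alpha[f]_b .$$
\end{itemize}
\end{lm}

\begin{proof}
The $L^2$ bounds and the second part of (a) follow from the
Cauchy--Schwarz inequality. The quadratic form $[\cdot]^2$ and the
kernel $\kappa_\rho$ are invariant under $O(d+1)$, so both are diagonal
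in spherical harmonics. This gives the first part of (a).

For $|s-s'|\le\rho$, the exponential in \eqref{eq:B} is bounded, and
its Lipschitz constant in $u$ is at most $\lambda=C(1+|b|)\rho$. Since
$\int_0^\infty\min(1,\lambda^2r^2)r^{-1-2\alpha}dr=C\lambda^{2\alpha}$,
we obtain (b).

For (c), partition $\Sp$ into sets $D$ of diameter at most $\rho_1$ and
measure at least $c\rho_1^d$. Let $f_D(s)$ be the mean of
$\tilde f(\cdot,s)$ over $D$. Replacing $\tilde f$ by
$\sum_D1_D(u)f_D(s)$ changes it by at most $C\rho_1^\alpha[f]_b$ in
$L^2$, and the new function is supported close to $\Lambda$.

The mixed Hessian $\partial_u\partial_s\log|u-s|$ is invertible. Indeed,
in stereographic coordinates it equals $-|u-s|^{-2}$ times a reflection.
By H\"ormander's theorem \cite{Hor}, an integral operator with kernel
$\chi(u,s')e^{-2ib\Phi(u,s')}$ has $L^2$ norm $O(|b|^{-d/2})$ whenever
$\chi$ is a fixed smooth function on whose support this Hessian is
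invertible. We take $\chi=e^{-2d\Phi}$ near $\overline\Lambda$. For
fixed $s$ and $D$, apply this to the function
$s'\mapsto\kappa_\rho(s,s')f_D(s')$. The integral over $u\in D$ of the
squared modulus of \eqref{eq:B} is then at most
$$C|b|^{-d}\int\kappa_\rho(s,s')^2|f_D(s')|^2ds'.$$
Integration over $s$ gives $C(|b|\rho)^{-d}\|f_D\|_{L^2(\Sp)}^2$.
Finally, $\sum_D\|f_D\|_{L^2(\Sp)}^2\le C\rho_1^{-d}\|f\|_2^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
We have $\cL_zf=\cL_{ib}\big(\sum_F1_{\Lambda_F}e^{-(z-ib)\beta_{r_F}}f\big)$,
and each $\beta_{r_F}$ is smooth on $\Sp\times\Sp$. So Lemma \ref{lm:LY}
gives the first assertions on $\cU$, and \eqref{eq:interp} transfers
them to $\cS'$ and $\cH$.

Let $\eta>0$ be small. The constants $C$ below do not depend on it. By
Proposition \ref{prop:compl} and Lemma \ref{lm:LY}, there are $m$ and
$\delta^*\le\eta^2$ such that, for all $b$ and all $\delta\le\delta^*$,
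the operator $X=\cL_{ib}^m$ satisfies
\begin{equation}\label{eq:X}
\|Xf\|_2\le\|f\|_2,\qquad\delta^\alpha[Xf]_b\le\eta\|f\|_\cU .
\end{equation}
Put $\rho=\eta\delta$ and choose $\delta\le\delta^*$ so that
\begin{equation}\label{eq:delta}
(1+|b|)\rho\delta\le\eta^{1/2}.
\end{equation}
Then $X$, $\sA$ and $\sB$ have norm at most $C$ on $\cU$. As
$X^\sharp=X$ and $\sA^\sharp=\sB$, the same holds on $\cS'$. By Lemma
\ref{lm:smooth}(a) and \eqref{eq:X},
$$\|X(1-\sA)\|_\cU\le C\eta^\alpha,\qquad\|(1-\sA)X\|_\cU\le C\eta .$$
Since $((1-\sB)X)^\sharp=X(1-\sA)$, it follows from \eqref{eq:interp}
that the first two terms of
$$X=(1-\sB)X+\sB(1-\sA)X+\sB\sA X$$
have norm at most $C\eta^{\alpha/2}$ on $\cH$. The operator $\sB\sA$
has a smooth kernel, so it is compact from $\cS'$ to $\cU$. This proves
(a) for small $\eta$.

For large $|b|$ we can choose $\delta\le\delta^*$ with equality in
\eqref{eq:delta}. Put $\rho_1=\delta/\eta$, so that
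$|b|\rho\rho_1\ge\eta^{-1/2}/2$. Parts (c) and (b) of Lemma
\ref{lm:smooth}, with \eqref{eq:X}, give
$$\|\sB Xf\|_2\le C(\eta^{d/4}+\eta^{1-\alpha})\|f\|_\cU,\qquad
\delta^\alpha[\sB Xf]_b\le C(\eta+\eta^{\alpha/2})\|f\|_\cU .$$
So $\|\sB X\|_\cH\le C\eta^{\alpha/4}$. As $X=(1-\sB)X+\sB X$, this
proves (b) for small $\eta$.
\end{proof}

\section{A renewal theorem and exponential mixing}\label{sec:renewal}

We now turn the spectral estimates into a statement about lengths.

\begin{prop}\label{prop:renewal}
There are $\sigma>0$ and $N$ with the following property. If
$a(x,y,r)$ is smooth on $Y\times Y\times\RR$ and supported in
$|r|\le r_0$, then for $t\ge0$
$$\sum_{k\ge0}\int_\Lambda a(x,T^kx,\beta_k(x)-t)\,d\mu
=\frac1M\int_\Lambda\!\int_\Lambda\!\int_\RR a\,dr\,d\mu\,d\mu
+O_{r_0}\big(e^{-\sigma t}\|a\|_{C^N}\big).$$
\end{prop}

\begin{proof}
Expanding in spherical harmonics in the four sphere variables, and
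enlarging $N$, we may assume that $a=f(x)h(y)\psi(r)$. By
\eqref{eq:linear}, the series
$$R(z)=\sum_{k\ge0}\int_\Lambda f\cdot h\circ T^k\,e^{-z\beta_k}\,d\mu
=\sum_{k\ge0}\big(\cL_z^k(1_\Lambda f),h\big)$$
converges for ${\rm Re}\,z>0$. Normalise $\|f\|_{C^1}=\|h\|_{C^1}=1$,
so that $\|1_\Lambda f\|_\cU$ and $\|h\|_\cS$ are at most $C(1+|b|)$.
By Proposition \ref{prop:gap}(b) there is $\sigma>0$ such that
$\|\cL_z^m\|_\cH\le1/2$ for $|{\rm Re}\,z|\le\sigma$ and
$b={\rm Im}\,z$, $|b|\ge b_0$. In this region the series converges
locally uniformly, and $|R(z)|\le C(1+|z|)^2$.

Let $\Pi_b$ be the orthogonal projection of $L^2$ onto the fixed
vectors of $\cL_{ib}$. By Proposition \ref{prop:erg}, the range of
$\Pi_0$ is spanned by $1_\Lambda$. We claim that $\Pi_b=0$ for $b\ne0$.
A non-zero fixed vector $f_0$ has constant modulus on $\Lambda$, by
ergodicity, and then $f_0^j$ is fixed by $\cL_{ijb}$. But for large $j$
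the powers of $\cL_{ijb}$ tend weakly to zero in $L^2$, by Proposition
\ref{prop:gap}(b) and the density of $\cU$ and $\cS$. This proves the
claim.

Now fix $b$, and choose $\delta$ as in Proposition \ref{prop:gap}(a).
For $z$ near $ib$, the essential spectral radius of $\cL_z$ on $\cH$ is
less than one. So $(1-\zeta\cL_z)^{-1}$ is meromorphic in $\zeta$ on a
disc of radius greater than one. For $f_1\in\cU$ and $h_1\in\cS$, the
function $((1-\zeta\cL_z)^{-1}f_1,h_1)$ has Taylor series
$\sum\zeta^k(\cL_z^kf_1,h_1)$. The mean ergodic theorem gives
$$\lim_{\zeta\uparrow1}(1-\zeta)\big((1-\zeta\cL_{ib})^{-1}f_1,h_1\big)
=(\Pi_bf_1,h_1).$$
Since $\cU$ is dense in $\cH$ and $\cS$ separates its points, the pole
at $\zeta=1$ is at most simple, and the spectral projection agrees with
$\Pi_b$ on $\cU$. For $b\ne0$, therefore, $1-\cL_{ib}$ is invertible.
For $b=0$, the eigenvalue $1$ is algebraically simple. It continues to
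a holomorphic eigenvalue $\lambda(z)$ of $\cL_z$, with
$$\lambda'(0)=-\frac{(\cL_0\beta,1_\Lambda)}{\mu(\Lambda)}=-\frac M{\mu(\Lambda)}.$$
In both cases, $((1-\cL_z)^{-1}1_\Lambda f,h)$ continues $R(z)$ to a
neighbourhood of $ib$.

Cover $[-b_0,b_0]$ by finitely many such neighbourhoods and decrease
$\sigma$. Then $R$ is meromorphic for ${\rm Re}\,z\ge-\sigma$. Its only
possible pole is a simple one at $0$, with residue
$M^{-1}\int_\Lambda f\,d\mu\int_\Lambda h\,d\mu$, and
$|R(z)|\le C(1+|z|)^2$ on the lines ${\rm Re}\,z=\pm\sigma$. Put
$\hat\psi(z)=\int\psi(r)e^{zr}dr$, which is
$O(\|\psi\|_{C^4}(1+|z|)^{-4})$ in the strip. By Fourier inversion, the
sum in the proposition equals
$$\frac1{2\pi i}\int_{{\rm Re}\,z=\sigma}R(z)\hat\psi(z)e^{zt}\,dz .$$
Moving the contour to ${\rm Re}\,z=-\sigma$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mix}]
Suppose first that $f,h$ are smooth and compactly supported over the
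interiors of the cells. Regard them as functions of
$(x,\theta)\in Y\times\RR$, extended by zero. By \eqref{eq:beta},
$$M\int f\cdot h\circ\varphi_t\,d\nu=\sum_{k\ge0}\int_\Lambda\int
f(x,\theta)\,h(T^kx,\theta+t-\beta_k(x))\,d\theta\,d\mu .$$
Apply Proposition \ref{prop:renewal} to the function
$\int f(x,\theta)h(y,\theta-r)\,d\theta$. This proves the estimate with
$C^N$ norms. A H\"older function of norm one is within $O(\eps^c)$ in
$L^2$ of such a smooth function, of $C^N$ norm $O(\eps^{-N})$. Take
$\eps=e^{-c't}$ with $c'$ small.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:count}

Let $h$ be a real function which agrees on each $\Lambda_F$ with a
smooth function on $Y$. Put $\bar h=M^{-1}\int_\Lambda h\,d\mu$. For a
closed regular trajectory $\gamma$, let $h(\gamma)$ be the sum of $h$
over its periodic orbit. Theorem \ref{thm:main} will follow from the
next result, in which constants may depend on $h$.

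\begin{prop}\label{prop:count}
Summing over closed regular trajectories, we have
$$\sum_{\ell(\gamma)\le L}h(\gamma)=\bar h\,\frac{e^{dL}}d+O\big(e^{(d-c)L}\big).$$
\end{prop}

Let $t$ be large, let $e^{-t/2}\le\eps\le c$, and let $C_1$ be a fixed
constant, large compared with those of Lemma \ref{lm:box}.

\begin{dfn}
A point $x\in\Lambda_w$, $|w|=m$, is \emph{returning} if
$\dist(x,T^mx)\le\eps$ and $|\beta_m(x)-t|\le2$. The word $w$ is
\emph{bad} if it has a returning point $x$ with
$\dist(T^kx,Z)\le C_1\eps$ for some $0\le k\le m$. It is \emph{good} if
it has a returning point and is not bad.
\end{dfn}

\begin{lm}\label{lm:bad}
There are at most $e^{dt+o(t)}$ good words and at most
$\eps\,e^{dt+o(t)}$ bad words.
\end{lm}

\begin{proof}
For the first bound, cover $\Sp$ by $O(e^{dt})$ balls of radius
$e^{-t}$ and use Corollary \ref{cor:words}.

Let $w$ be bad, with $x=(u,s)$ and $k$ as in the definition. Put
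$t'=\beta_k(x)$. Reversing time if necessary, we may assume
$t'\le t/2+1$. There are $O(t)$ choices for the integer part of $t'$,
and we fix one. Write $w=w_1w_2w_3$, where $|w_1|=k$ and the sums of
$\beta$ along the three parts are
$$t',\qquad t/2+O(1),\qquad t/2-t'+O(1).$$
Let $g=g_{w_1}$, and let $s^*=g_ws$ be the second coordinate of $T^mx$.
As $|s^*-s|\le\eps$, Lemma \ref{lm:box} gives
$|g'(s^*)|\asymp e^{-t'}$ and $|gs^*-gs|\le C\eps e^{-t'}$. So the line
$y=(gu,gs^*)$ lies in the $C\eps$-neighbourhood of $Z$. This
neighbourhood is covered by $O(\eps e^{dt})$ balls of radius
$e^{-t/2}$. We fix the ball containing $y$ and apply Corollary
\ref{cor:words} three times.

Firstly, $gu$ is known to within $Ce^{-t/2}$, which leaves $e^{o(t)}$
choices for $w_2$. Secondly, $gs$ is known to within $Ce^{-t'}$, which
leaves $e^{o(t)}$ choices for $w_1$. Once $w_1$ is chosen, $g$ is
known. By \eqref{eq:mob}, $s^*$ is then known to within $Ce^{t'-t/2}$,
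and this leaves $e^{o(t)}$ choices for $w_3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Let $\psi$ be smooth and supported in $[-1,1]$. Let $\chi_\eps$ be a
smooth cut-off on $Y$ with $C^j$ norm $O_j(\eps^{-j})$, equal to $0$
within $\eps/2$ of $Z$ and to $1$ at distance at least $\eps$ from $Z$.
Extend $h$ by zero outside $\Lambda$. For $x=(u,s)$ and $y=(u',s')$ in
the same copy put
$$a(x,y,r)=\chi_\eps(x)h(x)e^{2d\Phi(x)}\kappa_\eps(u,u')\kappa_\eps(s,s')\psi(r),$$
and put $a=0$ otherwise. This function is smooth, and Proposition
\ref{prop:renewal} gives
\begin{equation}\label{eq:sumI}
\sum_wI_w=\bar h\int\psi+O\big((\eps+\eps^{-C}e^{-\sigma t})\|\psi\|_{C^N}\big),
\end{equation}
where $I_w$ is the integral of $a(x,g_wx,\beta_{g_w}(x)-t)$ over
$\Lambda_w$ with respect to $\mu$. Only returning points contribute to
$I_w$.

Let $x=(u,s)$ be a returning point of $w$, and let $g=g_w$. By Lemma
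\ref{lm:box}, $g$ contracts $B(s,2\eps)$ into itself, and $g^{-1}$
contracts $B(gu,2\eps)$ into itself. So $g$ is loxodromic, with an
attracting fixed point $s_w\in B(s,2\eps)$ and a repelling fixed point
$u_w\in B(gu,2\eps)$. Put $x_w=(u_w,s_w)$ and $\ell_w=\beta_g(x_w)$. By
\eqref{eq:mob}, $|g'(u_w)|=e^{\ell_w}$. All returning points of $w$ lie
in
$$Q=g^{-1}B(u_w,2\eps)\times B(s_w,2\eps)\subset Q_w(x,4\eps).$$
This set has measure $O(\eps^{2d}e^{-dt})$, so
$|I_w|\le Ce^{-dt}\|\psi\|_\infty$.

Suppose that $w$ is good. By Lemma \ref{lm:box}(b), the successive
images of the connected set $Q_w(x,4\eps)$ stay at distance at least
$\eps$ from $Z$. Inductively, this set lies in $\Lambda_w$. In
particular $x_w\in\Lambda_w$ is a periodic point of $T$. On $Q$ we have
$\chi_\eps=1$, $h=h(x_w)+O(\eps)$ and $\beta_g=\ell_w+O(\eps)$. Since
$|gs-s_w|\le C\eps e^{-t}$ on $B(s_w,2\eps)$,
$$\int_{B(s_w,2\eps)}\kappa_\eps(s,gs)\,ds=1+O(e^{-t}).$$
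After the substitution $v=gu$, the same argument for $g^{-1}$ gives
$$\int_{g^{-1}B(u_w,2\eps)}\kappa_\eps(u,gu)\,du=e^{-d\ell_w}(1+O(\eps)).$$
Therefore
$$I_w=h(x_w)e^{-d\ell_w}\psi(\ell_w-t)+O\big(\eps e^{-dt}\|\psi\|_{C^1}\big).$$

Conversely, a solution of $T^mx=x$ with $|\beta_m(x)-t|\le1$ is a
returning point of its word $w$, and $x=x_w$. By Lemma \ref{lm:bad},
the bad words and the errors from the good words contribute
$\eps e^{o(t)}\|\psi\|_{C^1}$ in total. Take $\eps=e^{-c't}$ in
\eqref{eq:sumI}, with $c'$ small, and group the periodic points into
orbits. We obtain
\begin{equation}\label{eq:smoothcount}
\sum_\gamma\sum_{j\ge1}h(\gamma)\,e^{-dj\ell(\gamma)}\psi(j\ell(\gamma)-t)
=\bar h\int\psi+O\big(e^{-ct}\|\psi\|_{C^N}\big).
\end{equation}

It remains to remove the smoothing. Writing $h$ as a difference, we may
assume $h\ge0$. Approximate $e^{dr}1_{(-1/2,0]}(r)$ from above and
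below by functions $\psi$ with $C^N$ norm $O(e^{Nc''t})$ and $L^1$
error $O(e^{-c''t})$, where $c''$ is small. Then \eqref{eq:smoothcount}
gives
$$\sum_{t-1/2<j\ell(\gamma)\le t}h(\gamma)
=\bar h\int_{t-1/2}^te^{dr}dr+O\big(e^{(d-c)t}\big).$$
Sum over $t=L,L-\frac12,\dots$. By \eqref{eq:linear}, the lengths are
bounded away from zero and only finitely many lie in a bounded range.
So the terms with $j\ge2$ contribute $O(Le^{dL/2})$, and the
proposition follows.
\end{proof}

We next show that the cutting in Section \ref{sec:lines} loses few
trajectories. Let $\gamma$ be a closed billiard trajectory of
${\bf P}$, with $|\ell(\gamma)-t|\le1$, which meets a ridge of a cell.
Choose a point $p$ of $\gamma$ which is not a point of reflection, and
a cell containing $p$. A thin tube about $\gamma$ unfolds from this
cell to a tube about the axis of an isometry $g^{-1}$ of translation
length $\ell(\gamma)$. Take $p',p''$ in the interior of the cell, close
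to $p$. The segment from $p'$ to $g^{-1}p''$ stays in the tube. For
almost all $p',p''$ it gives a regular trajectory, whose word $w$
satisfies $g_w=g$. If $p',p''$ are close enough to $p$, then $w$ is bad
for $\eps=e^{-t/2}$. The word determines the initial cell and the axis
of $g$, and so it determines $\gamma$.

By Lemma \ref{lm:bad}, there are at most $e^{(d-1/2)t+o(t)}$ such
trajectories, and each has $O(t)$ reflections. They are therefore
negligible in Theorem \ref{thm:main} and Corollary \ref{cor:mean}. The
same argument applies to the closed geodesics of a cone-manifold which
avoid the singular locus but meet a ridge.

Now take $h=\beta$ in Proposition \ref{prop:count}. Then
$h(\gamma)=\ell(\gamma)$ and $\bar h=1$, so
$$\sum_{\ell(\gamma)\le L}\ell(\gamma)=\frac{e^{dL}}d+O\big(e^{(d-c)L}\big).$$
Partial summation gives the formula for $N_{\bf P}(L)$. Next, let $f$
be smooth and compactly supported over the interiors of the cells, and
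take $h(x)=\int f(x,\theta)\,d\theta$. Then $h(\gamma)=\int_\gamma f$
and $\bar h=\int f\,d\nu$, which proves equidistribution for such $f$.
The measures involved are probability measures, and $\nu$ gives full
mass to the interiors of the cells. So the convergence extends to all
continuous $f$. \qed

\begin{proof}[Proof of Corollary \ref{cor:mean}]
Let $h$ be the indicator function of the union of the $\Lambda_F$ with
$F\subset\partial{\bf P}$, so that $h(\gamma)=q(\gamma)$. In the
normalisation for which $S{\bf P}$ has mass
$|\Sp^{n-1}|\,{\rm vol}({\bf P})$, the flux of Liouville measure
through $F$ is $|{\mathbb B}^{n-1}|\,{\rm area}(F)$. So $1/\bar h$ is
the stated limit, and Proposition \ref{prop:count} applies. For $n=2$
the limit is $\pi$ times the area divided by the perimeter. Among
hyperbolic $k$-gons of given perimeter, the area is uniquely maximised
by the regular one \cite{Bez}.
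\end{proof}

\appendix

\section{The number of crossings in unit time}\label{app:cross}

For billiards in a convex polyhedral angle, the following fact is due
to Sinai \cite{Sin}. We include a proof for general tables.

\begin{lm}\label{lm:cross}
In any table, the number of facets crossed by a regular trajectory of
length at most $\pi$ is bounded.
\end{lm}

\begin{proof}
We use induction on the dimension $n\ge1$, allowing also tables whose
cells lie in open hemispheres of the unit sphere. For $n=1$, a whole
cell is traversed between any two crossings.

Suppose that the statement fails in dimension $n$. Subdividing, we find
regular trajectories with lengths tending to zero and unboundedly many
crossings, whose initial points converge to a point $p$. Let $p$ lie in
the relative interior of a face of codimension $k$. The maps $r_F$
carry faces isometrically to faces, and there are only finitely many
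isometries between two faces. So the successive identifications take
$p$ to finitely many points. Short trajectories starting near $p$ stay
near these points, and cross only facets which contain them.

If $k\le1$, there is at most one crossing. If $k\ge2$, project each of
these cells to the unit sphere of the normal space of its face. The
images are convex polyhedra in open hemispheres of $\Sp^{k-1}$, and
with the induced pairings they form a table of dimension $k-1<n$. In
the hyperboloid or spherical model, the projection to the normal space
is linear. So each of our trajectories projects to a regular trajectory
of length less than $\pi$, with the same crossings. This contradicts
the induction hypothesis.
\end{proof}

\end{document}
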